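# Dilute one-dimensional Bose liquids: the dynamics beyond the quintic approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quintic nonlinear Schrödinger equation has been proposed as the long-wavelength theory of every dilute one-dimensional Bose gas with short-ranged repulsion. We derive it from the many-body Schrödinger equation, together with its first correction in the scattering length. In the thermodynamic limit, the corrected equation gives the mean density and current up to an error of second order in the gas parameter, as long as the flow stays smooth and free of vacuum. The result covers every smooth finite-range repulsion that is positive at contact. Neither integrability nor local equilibrium is assumed.

---

Atoms in tight waveguides have made the strongly repulsive one-dimensional Bose gas a laboratory system [1], and its large-scale motion can now be recorded [2]. At low density the particles avoid each other as free fermions do [3], so this motion lies outside the Gross–Pitaevskii theory.

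Kolomeisky, Newman, Straley and Qi [4] proposed a replacement, intended for any short-ranged repulsion. In units $\hbar=2m=1$ their equation is the case $a=0$ of
$$i\partial_t\Phi=\left[-\partial_x^2+V+\mu(|\Phi|^2)\right]\Phi,\qquad \mu(n)=\pi^2n^2\left(1+\tfrac83an\right),\tag{1}$$
where $a$ is the scattering length. The corresponding energy density and pressure are
$$e=\tfrac{\pi^2}{3}n^3(1+2an),\qquad p=n\mu-e=\tfrac{2\pi^2}{3}n^3(1+3an).\tag{2}$$

As an approximation, Eq. (1) is not new. It is the strong-coupling form of the local density theories built on the Lieb–Liniger gas [5], and its consequences for trapped clouds have been computed [6]. For that integrable gas, generalized hydrodynamics reduces to such a theory at zero temperature before shocks form [7]. Calculations for impenetrable bosons show that it can fail for interference patterns and after shocks [8]. These works either postulate the continuum description or rely on an exact solution.

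For a general repulsion, the theorems known to us are static [9,10]. In particular, Agerskov, Reuvers and Solovej [10] proved the energy (2) with an error of order $6/5$ in the gas parameter. Derivations of fluid equations from quantum dynamics assume ergodic properties [11], or concern mean-field and Gross–Pitaevskii-type scalings [12].

In this paper we derive Eq. (1) for a fixed potential at fixed low density, uniformly in the particle number. We use a modulated energy [13], and the main task is to bound the error in the pressure *linearly* by this energy. We do so by changing the range of the potential while transporting the particles with a flow adapted to two-body scattering. The pressure error is then the first derivative of a nonnegative function whose second derivative can be estimated.

**Accuracy of the continuum theory:** Put $N$ bosons on a ring of length $N$, with Hamiltonian $H=H_0+\sum_iV(x_i,t)$ and
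$$H_0=-\sum_i\partial_i^2+\sum_{i<j}v_\varepsilon(x_i-x_j),\qquad v_\varepsilon(s)=\varepsilon^{-2}v(s/\varepsilon).\tag{3}$$
Here $v\ge0$ is smooth and even, vanishes for $|s|\ge1$, and has $v(0)>0$. Thus $\varepsilon$ is the gas parameter. Let $f$ be the even solution of $2f''=vf$ that equals $s-\alpha$ for $s\ge1$. Then $a=\alpha\varepsilon$, which may have either sign.

With $\Phi=\sqrt n\,e^{iS}$ and $u=\partial_xS$, Eq. (1) becomes
$$\partial_tn+2\partial_x(nu)=0,\qquad \partial_tS+u^2+V+\mu(n)=r,\tag{4}$$
with $r=\partial_x^2\sqrt n/\sqrt n$. We shall allow any small $r$.

For a normalized solution $\Psi$ of $i\partial_t\Psi=H\Psi$, put $\psi=e^{-i\sum_iS(x_i,t)}\Psi$. Let $\rho$ and $J$ be the mean particle and momentum densities of $\psi$. Those of $\Psi$ are then $\rho$ and $J+u\rho$. Write $\tilde\rho=\rho-n$, let $Q$ be the quadratic form of $H_0$, and define
$$\mathcal E=Q(\psi)-\int(\mu\rho-p)\,dx,\qquad \Delta=\sup_\varphi\frac1N\left(\Big|\int\varphi\tilde\rho\,dx\Big|+\Big|\int\varphi J\,dx\Big|\right).\tag{5}$$
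Here $\mu$ and $p$ are evaluated at $n(x,t)$, and $\varphi$ runs over functions of $x/N$ with $C^4$ norm at most one.

*Theorem. Let $\varepsilon^2+N^{-1/3}\le\delta\le1$. Let $(n,S)$ solve (4) for $0\le t\le C_0N$, with $e^{iS}$ single-valued, $\int n\,dx=N$ and $n\ge1/C_0$. Suppose that $n,u,V$ and $r/\delta$ are smooth functions of $(x/N,t/N)$ with $C^6$ norms at most $C_0$. There are $\varepsilon_0>0$ and $C$, depending only on $v$ and $C_0$, with the following property. If $\varepsilon\le\varepsilon_0$, $\mathcal E(0)\le C_0N\delta$ and $\Delta(0)\le C_0\delta$, then*
$$|\mathcal E(t)|\le CN\delta,\qquad \Delta(t)\le C\delta\qquad(0\le t\le C_0N).\tag{6}$$
*The same conclusion holds if $\psi(0)$ is the ground state of $H_0-\sum_i\mu(n(x_i,0))$.*

For Eq. (1) one has $r=O(N^{-2})$, and for the Euler equations $r=0$. Both are therefore accurate to $O(\varepsilon^2+N^{-1/3})$, over the times that sound needs to cross the system. For the quintic equation of Ref. [4] one has $r=O(\varepsilon+N^{-2})$, which gives the accuracy $O(\varepsilon+N^{-1/3})$. We show at the end that this first-order error is really present.

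Below, $c$ and $C$ are positive constants independent of $N$, $\varepsilon$ and $\delta$. A function is *slow* if it is smooth and bounded in $C^3$ as a function of $(x/N,t/N)$. Brackets $\langle\cdot\rangle$ denote expectations in $\psi$.

Since $\partial_tV=O(1/N)$, the energy balance gives $Q(\psi)\le CN$ at all times considered. This proves (6) for bounded $N$, so we take $N$ large. By density we may take $\Psi$ smooth.

**Short distances:** We order the particles, with $x_i\le x_{i+1}$ and $x_{i+N}=x_i+N$. Let $\bar x_{ij}$ be the midpoint of a pair, and put
$$s_i=x_{i+1}-x_i,\qquad \hat s_i=s_i+\varepsilon,\qquad \tau_i=\frac{\varepsilon}{\hat s_i\hat s_{i+1}},\qquad d_i=\partial_{i+1}-\partial_i .$$

It will be useful to let the pair $(i,j)$ interact through $v_{ij}=v_{\epsilon(\bar x_{ij})}(x_i-x_j)$, where $\epsilon(x)/\varepsilon\in[\frac12,\frac32]$ is slow. Put $f_\epsilon(s)=\epsilon f(s/\epsilon)$ and $\beta=f_\epsilon'/f_\epsilon$, so that $2\beta'+2\beta^2=v_\epsilon$ and $\beta(0)=0$. The symbols $v_i,\beta_i,\bar x_i$ refer to the pair $(i,i+1)$.

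Fix $s_*\le1$ such that $v\ge v_0>0$ on $[0,s_*]$. Let $\mathcal P(b)$ be the number of non-adjacent pairs at distance at most $b$. Then
$$\mathcal P(2\varepsilon)\le C\,\mathcal P(s_*\varepsilon/2)+C\varepsilon^2\sum_i\tau_i^2 .\tag{7}$$
Indeed, each particle counted on the left is the end of a consecutive triple of length at most $2\varepsilon$. There are at most $C\varepsilon^2\sum\tau_i^2$ such particles. Sort them into cells of length $s_*\varepsilon/2$, with occupations $\nu_c$. The left side is at most $C\sum\nu_c^2$, and an occupied cell contains at least $(\nu_c-1)(\nu_c-2)/2$ non-adjacent pairs.

Hardy's inequality, applied after a cutoff near $s=0$, gives for every $b>0$
$$\int_0^b\frac{|\phi|^2}{(s+\varepsilon)^2}\,ds\le C\int_0^b\left(|\phi'|^2+\varepsilon^{-2}1_{s\le s_*\varepsilon/2}|\phi|^2\right)ds .$$
Apply this to each particle as it moves between its neighbors. With (7) we obtain
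$$\Big\langle\sum_i\hat s_i^{-2}+\varepsilon^{-2}\mathcal P(2\varepsilon)\Big\rangle\le CQ .\tag{8}$$

The departure of $\psi$ from two-body scattering will be measured by
$$\mathcal N=\sum_i\Big\|\frac{\varepsilon}{\hat s_i}(d_i-2\beta_i)\psi\Big\|^2+\Big\langle\sum_i\tau_i^2+\varepsilon^{-2}\mathcal P(2\varepsilon)\Big\rangle .\tag{9}$$

**Energy of a uniform gas:** Take $\nu$ particles in an interval of length $L\asymp N^{2/3}$, with no boundary condition. Let the range be constant, and call it $\varepsilon$. We claim that for every constant $n\in[1/C_0,C_0]$,
$$Q\ge\mu(n)\nu-p(n)L+c\mathcal N-C\delta\Big\langle L+\nu+\sum_i\hat s_i^{-2}\Big\rangle ,\tag{10}$$
where only gaps inside the interval are counted. The case $\nu=0$ is trivial.

Let $B$ be a Lipschitz vector field on the ordered region whose outward normal component is nonnegative. Integration by parts gives
$$Q\ge\|(\nabla-B)\psi\|^2+\langle\mathcal L_B\rangle,\qquad \mathcal L_B=\sum_{i<j}v_{ij}-\operatorname{div}B-|B|^2,\tag{11}$$
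with equality if $B$ is tangent to the boundary. This device is familiar from many-particle Hardy inequalities and Jastrow ground states [14].

Put $\ell=N^{1/6}$ and $k(y)=1/[\ell\sinh(y/\ell)]$. For points $y_1<\dots<y_\nu$ define
$$B^0_i=\sum_{j\ne i}k(y_i-y_j),\qquad M_{ij}=\operatorname{sech}\frac{y_i-y_j}{2\ell}.$$
If $A_1+A_2+A_3=0$, then $\sum\sinh A_j=4\prod\sinh(A_j/2)$. Hence the cyclic sum of $k(y_1-y_2)k(y_1-y_3)$ is $-M_{12}M_{23}M_{31}/2\ell^2$. Also $-k'-k^2=\operatorname{sech}^2(y/2\ell)/2\ell^2$. Therefore
$$\mathcal F:=-\sum_{i\ne j}k'(y_i-y_j)-|B^0|^2=\frac{\operatorname{tr}M^3-\nu}{6\ell^2}.\tag{12}$$

To bound the trace, let $\kappa$ be convolution with $\operatorname{sech}(y/2\ell)$. Its symbol is $2\pi\ell\operatorname{sech}(\pi\ell q)>0$, so the kernel of $\kappa^3$ equals $2\pi^2\ell^2$ on the diagonal. The matrix $M$ has the same nonzero eigenvalues as $\hat M=\sum_i|\kappa^{1/2}\delta_{y_i}\rangle\langle\kappa^{1/2}\delta_{y_i}|$.

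Let $I=[y_1-\ell^2,y_\nu+\ell^2]$ and $G=\kappa1_I\kappa$. The kernel of $\kappa^{3/2}$ is a multiple of a fixed Schwartz function of $y/\ell$, so
$$\operatorname{tr}\hat MG\ge2\pi^2\ell^2\nu(1-C\ell^{-2}).$$
Jensen's trace inequality gives $\operatorname{tr}G^{3/2}=\operatorname{tr}(1_I\kappa^21_I)^{3/2}\le2\pi^2\ell^2|I|$. Hölder's inequality then yields $\operatorname{tr}M^3\ge2\pi^2\ell^2(1-C\ell^{-2})\nu^3/|I|^2$. By convexity of the cube, for any bounded $n_*>0$,
$$\mathcal F\ge\pi^2n_*^2\nu-\tfrac{2\pi^2}{3}n_*^3\,(y_\nu-y_1+2\ell^2)-C\nu\ell^{-2}.\tag{13}$$

We now choose the $y_i$ as functions of the positions. For this construction we measure lengths in units of $\varepsilon$, so that $\ell$ stands for $\ell/\varepsilon$.

Since $v(0)>0$, there is $C_2$ such that $\beta(s)\ge3s/C_2$ on $[0,1]$. Set $y_{i+1}-y_i=\sigma_i=\sigma(s_i)$, where
$$\sigma(s)=\sqrt{f(s)^2+K^2}+C_1\min(Ks,C_2)\,\min\{1,2(1-s)_+\}.\tag{14}$$
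First $C_1$ and then $K$ will be fixed large, depending only on $v$. We may assume $\ell\ge K$. Dependence of constants on $K$ is shown by a subscript. Note that $\sigma\ge K$ everywhere, that $\sigma\le2K$ on $[0,1]$, and that $c_K\hat s\le\sigma\le C_K\hat s$.

Take
$$B=B^0+\sum_ig_i\nabla s_i,\qquad g_i=\beta_i-k(\sigma_i).$$
For a given gap $i$, let $Y$ run over the sums $\sigma_{i+1}+\dots+\sigma_{i+m}$ and $\sigma_{i-1}+\dots+\sigma_{i-m}$ with $m\ge1$. Then
$$\operatorname{div}B^0=\sum_i\sigma_i'\Big[2k'(\sigma_i)+\sum_Yk'(Y+\sigma_i)\Big],\qquad B^0_{i+1}-B^0_i=2k(\sigma_i)-\sum_Y[k(Y)-k(Y+\sigma_i)].\tag{15}$$

Insert this in $\mathcal L_B$ and use (12). By $2\beta'+2\beta^2=v$, the remaining terms that involve the gap $i$ alone add up to $2k(\sigma_i)^2-2|k'(\sigma_i)|\ge-\ell^{-2}$. Thus
$$\begin{aligned}\mathcal L_B\ge{}&\mathcal F-\nu\ell^{-2}+v_0\mathcal P(s_*)+2\sum_ig_ig_{i+1}\\&+\sum_i\sum_Y\Big\{(\sigma_i'-1)|k'(Y+\sigma_i)|+2g_i[k(Y)-k(Y+\sigma_i)]\Big\}.\end{aligned}\tag{16}$$

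Call a gap *wide* if $s\ge C_2/K$. For a wide gap,
$$g\ge\beta-1/\sigma\ge0,\qquad \omega:=\sigma'+2\beta\sigma-3\ge K^2/2\sigma^2 .$$
For $s\le\frac12$ this follows from $\sigma'\ge0$ and $\beta\sigma\ge3$. For $\frac12\le s\le1$ it follows from $2\beta\sigma\ge3K/C_2$ and $\sigma'\ge-2C_1C_2$. For $s\ge1$ it follows from $\beta=1/f$ and $\omega=(\sigma-f)(2\sigma-f)/f\sigma$. Since $k$ is convex on $(0,\infty)$, each brace in (16) is at least $\omega|k'(Y+\sigma_i)|$.

For the other, *narrow*, gaps we have $\sigma_i'\ge C_1K$ and $g_i\ge-1/\sigma_i$. Also $|k'(Y)|\le C|k'(Y+\sigma_i)|$, because $\sigma_i\le2K$ and $Y,\ell\ge K$. Each brace is therefore at least $\frac12C_1K|k'(Y+\sigma_i)|$.

A product $g_ig_{i\pm1}$ can be negative only if one of its gaps, say $i$, is narrow. Since $g\le CK^2/\sigma^2+1/\ell$ for every gap,
$$2g_ig_{i\pm1}\ge-CK(\sigma_i+\sigma_{i\pm1})^{-2}-C/\ell ,$$
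with $C$ independent of $C_1$ and $K$. As $|k'(y)|\ge y^{-2}-C\ell^{-2}$, the brace with $Y=\sigma_{i\pm1}$ absorbs the first term when $C_1$ is large.

For either kind of gap we are left with at least $K^2/[2\sigma_i^2(\sigma_i+\sigma_{i\pm1})^2]$ on each side, up to the errors in $\ell$. These terms sum to at least $c_K\sum\tau_i^2$.

The field $B$ may still violate the boundary condition when three particles meet. We replace it by $B'=B-B^c$, where
$$B^c=\sum_{j\ge i+2}\theta_{ij}\nabla(x_j-x_i),\qquad \theta_{ij}=\Big(1-\frac{x_j-x_i}{s_*}\Big)_+k(y_j-y_i)\le\frac1{K(j-i)} .$$
Then $B'=\sum_{i<j}b_{ij}\nabla(x_j-x_i)$, with $b_{i,i+1}=\beta_i$ and otherwise $b_{ij}=\min\{1,(x_j-x_i)/s_*\}k(y_j-y_i)$.

On the face $s_i=0$ we have $b_{i,i+1}=0$ and $b_{ij}\le b_{i+1,j}$ for $j\ge i+2$, and symmetrically on the left. For $j\ge i+3$ this holds because $k$ decreases. For $j=i+2$ it follows from $\beta\ge3s/C_2$ on $[0,1]$ with $K$ large, and from $\beta\ge1/\sigma$ beyond. Hence $B'_{i+1}\le B'_i$ on this face. Also $B'_1\le0\le B'_\nu$. So (11) applies to $B'$.

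The difference $\mathcal L_{B'}-\mathcal L_B=\operatorname{div}B^c+2B\cdot B^c-|B^c|^2$ is bounded by $C\mathcal P(s_*)/K$. For the first term use $|\sigma'|\le CK$ and $|k'(y)|\le C/y^2$. For the second use $|B_j-B_i|\le C(j-i)$ when $x_j-x_i\le s_*$, which follows from (15). For the third use the Cauchy–Schwarz inequality and $\sum_mm^{-2}<\infty$. For large $K$ we conclude that
$$\mathcal L_{B'}\ge\mathcal F+c_K\sum_i\tau_i^2+\tfrac12v_0\mathcal P(s_*)-C_K\left(\nu\ell^{-2}+\ell^{-1}\#\{i:s_i\le1\}\right).\tag{17}$$

To recover the first term of (9), write
$$(d_i-2\beta_i)\psi=\nabla s_i\cdot(\nabla-B')\psi+(B'_{i+1}-B'_i-2\beta_i)\psi .$$
We have $|B^c|^2\le C\mathcal P(s_*)$. By (15),
$$\hat s_i^{-1}|B_{i+1}-B_i-2\beta_i|\le C_K\Big(\tau_{i-1}+\tau_i+\sum_{Y:\,m\ge2}Y^{-2}\Big).$$
Such a $Y$ is at least half the sum of the $m-1$ numbers $\sigma_j+\sigma_{j+1}$ that it contains. Jensen's inequality gives $Y^{-2}\le C_K(m-1)^{-3}\sum_j\tau_j$, summed over these $j$. By Minkowski's inequality, $\sum_i(\sum_{Y:m\ge2}Y^{-2})^2\le C_K\sum_j\tau_j^2$. With (7), the square in (11) and the two positive terms after $\mathcal F$ in (17) together dominate $c\mathcal N$.

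We return to the original units. The last term of (17) is at most $C\nu\ell^{-2}+C(\varepsilon/\ell)\sum\hat s_i^{-2}$, and both $\ell^{-2}$ and $\varepsilon/\ell$ are at most $\delta$. Equation (14) gives $\sigma\le s-a+C\varepsilon^2/\hat s$, so
$$y_\nu-y_1\le L-(\nu-1)a+C\varepsilon^2\sum_i\hat s_i^{-1}.$$
Use this in (13) with $n_*=n/(1-an)$. Then
$$\pi^2n_*^2+\tfrac{2\pi^2}{3}an_*^3=\mu(n)+O(\varepsilon^2),\qquad \tfrac{2\pi^2}{3}n_*^3=p(n)+O(\varepsilon^2),$$
and $\ell^2\le C\delta L$. This proves (10).

**Slowly varying fields:** Let $Q[w]$ be the energy with weight $w(x_i)$ on $|\partial_i\psi|^2$ and weight $w(\bar x_{ij})$ on $v_{ij}$. For slow $w\ge0$ and every normalized state on the ring,
$$Q[w]-\int w(\mu\rho-p)\,dx\ge c(\min w)\,\mathcal N-C\delta(Q+N).\tag{18}$$
Here $\mu$ and $p$ are evaluated at $n(x)$, with the local scattering length $\alpha\epsilon(x)$.

To prove this, cut the ring into boxes of length $L\asymp N^{2/3}$ and discard the interactions between boxes. In each box replace $w$, $n$ and $\epsilon$ by constants. By (8) this costs at most $C(L/N)(Q+N)$, including the change in $\mathcal N$. Apply (10) in each box with the other particles held fixed, and sum the errors with (8).

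Finally, average over translations of the grid. A term of $\mathcal N$ whose particles span at most $L/2$ is retained with probability at least $\frac12$. The other terms contain a gap of at least $L/4$, and by (8) they sum to at most $C\varepsilon^2Q$. This proves (18).

In particular, $\mathcal E_+:=\mathcal E+C'N\delta\ge N\delta$ for a suitable constant $C'$.

**Pressure:** For slow $h$, the momentum flux and its deviation from the linearized pressure are
$$\Sigma[h]=2Q[h]+\Big\langle\sum_{i<j}h(\bar x_{ij})\,\varepsilon\partial_\varepsilon v_\varepsilon(x_i-x_j)\Big\rangle,\qquad \mathcal R[h]=\Sigma[h]-\int h\,(p+p_n\tilde\rho)\,dx,\tag{19}$$
where a subscript $n$ denotes $d/dn$. For a vector field $X$ put
$$P_X=-i(X\cdot\nabla+\tfrac12\operatorname{div}X),\qquad \mathcal V_X=\frac{d}{d\lambda}Q(e^{-i\lambda P_X}\psi)\Big|_{\lambda=0}.$$
We shall construct a field $Z$, linear in $h$, such that
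$$|\mathcal R[h]+\mathcal V_Z|\le C\mathcal E_+ .\tag{20}$$
The term $\mathcal V_Z$ will turn out to be a time derivative up to a small error. A different corrector of a quantum modulated energy appears in Ref. [15].

We may assume $|h|\le1$. Since $\mu\rho-p=e+\mu\tilde\rho$ and $p=(2+a\partial_a)e$,
$$\mathcal R[h]=2\Big\{Q[h]-\int h(\mu\rho-p)\Big\}+\Big\{\Big\langle\sum_{i<j}h\,\varepsilon\partial_\varepsilon v_\varepsilon\Big\rangle-\int h\,a\partial_a(\mu\rho-p)\Big\}.\tag{21}$$
The first brace is $O(\mathcal E_+)$, by (18) with $w=1\pm h$.

For the second brace, let $Q_\lambda$ be the energy with range $\epsilon=\varepsilon(1+\lambda h)$, where $|\lambda|\le\frac12$. Write $h_i$ and $\epsilon_i$ for the values at $\bar x_i$. Choose a smooth $\eta$ with $0\le\eta\le1$ that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. Define
$$\begin{gathered}Z=\sum_iz_i\nabla s_i,\qquad z_i=\tfrac12\varepsilon h_i\,\xi(s_i/\epsilon_i)\,\eta_i,\\ \eta_i=\eta\Big(\frac{\hat s_i}{s_{i-1}}\Big)\eta\Big(\frac{\hat s_i}{s_{i+1}}\Big),\qquad \xi(s)=s-\frac{3}{f(s)^2}\int_0^sf^2 .\end{gathered}\tag{22}$$
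We have $\xi(0)=0$, and $\xi=\alpha-\text{const}/(s-\alpha)^2$ for $s\ge1$. Differentiating $\xi$ shows that, where $\eta_i\equiv1$,
$$\partial_{s_i}z_i+2\beta_iz_i+\partial_\lambda\log f_{\epsilon_i}(s_i)=0 .\tag{23}$$
So the flow of $Z$ carries the scattering solution for one range into that for another.

Where $\eta_i\ne0$, both neighboring gaps exceed $2\hat s_i$. It follows that $\eta_{i\pm1}=0$ wherever $\eta_i$ or $v_i$ is nonzero. It also follows that $Z$ moves neither member of a non-adjacent interacting pair. Finally, $Z$ is smooth on the closed ordered region and tangent to its faces.

Let $\psi_\lambda$ solve $\partial_\lambda\psi_\lambda=-iP_Z\psi_\lambda$ with $\psi_0=\psi$. This evolution preserves the norm, and the symmetric extension of $\psi_\lambda$ has finite energy. Put
$$\phi(\lambda)=Q_\lambda(\psi_\lambda)-\int(\mu_\lambda\rho-p_\lambda)\,dx ,\tag{24}$$
where $\mu_\lambda,p_\lambda$ use the scattering length $a(1+\lambda h)$ and $\rho$ is the density of $\psi$. The integral is affine in $\lambda$. Moreover $\phi(0)=\mathcal E$, and $\phi'(0)$ is the second brace of (21) plus $\mathcal V_Z$.

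Each particle moves by $O(\varepsilon)$, so replacing $\rho$ by the density of $\psi_\lambda$ changes (24) by $O(\varepsilon)$. Also $Q_\lambda(\psi_\lambda)\le\phi+CN$. Therefore (18) gives, after enlarging $C'$,
$$\phi_+:=\phi+C'N\delta\ge c\mathcal N+N\delta ,$$
where $\mathcal N$ now refers to $\psi_\lambda$ and the range $\epsilon$. We claim that
$$|\phi''|\le C\mathcal N+C(Q_\lambda+N)/N .\tag{25}$$

Granting this, $\phi_+''\le\gamma^2\phi_+$ for a constant $\gamma$. The comparison principle gives
$$0\le\phi_+(\pm\tfrac12)\le\phi_+(0)\cosh\tfrac\gamma2\pm\gamma^{-1}\phi'(0)\sinh\tfrac\gamma2 .$$
Hence $|\phi'(0)|\le C\mathcal E_+$, which proves (20). This last step is a variant of Glaeser's inequality [16].

To prove (25), write $\psi$ for $\psi_\lambda$ and use (11) with the tangent field $b=\sum_i\beta_i\eta_i\nabla s_i$. With $W=(\nabla-b)\psi$ we get
$$Q_\lambda=\|W\|^2+\Big\langle\sum_{\text{non-adjacent}}v_{ij}+\sum_i\mathcal L_i\Big\rangle,\qquad \mathcal L_i=(1-\eta_i)v_i+2\beta_i^2\eta_i(1-\eta_i)-\beta_id_i\eta_i .$$
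The derivative along the flow is $\mathcal D=\partial_\lambda+Z\cdot\nabla$. The non-adjacent terms feel only $\partial_\lambda$. Their contribution to $\phi''$ is at most $C\varepsilon^{-2}\langle\mathcal P(2\varepsilon)\rangle$.

Put
$$T_i=\sum_{|j-i|\le2}\tau_j,\qquad \Omega_i=\{\min(s_{i-1},s_{i+1})\le4\hat s_i\}.$$
Outside $\Omega_i$ we have $\eta_i=1$ and $\mathcal L_i=0$. Inside it, $\varepsilon\hat s_i^{-2}\le CT_i$.

Say that a function $F(s_{i-1},s_i,s_{i+1},\epsilon_i)$ has *degree* $-m$ if its derivatives of order $l$ are $O(\hat s_i^{-m-l})$, and it depends on $s_{i\pm1}$ only where $2\hat s_i\le s_{i\pm1}\le4\hat s_i$. The functions $\eta_i$ and $\xi(s_i/\epsilon_i)$ have degree $0$, while $\beta_i$ has degree $-1$ and $v_i$ has degree $-2$.

Wherever $\eta_i$ or $v_i$ is nonzero, $\mathcal D\bar x_i=0$, and hence $\mathcal Dh_i=0$ and $\mathcal D\epsilon_i=\varepsilon h_i$. All gaps satisfy $\mathcal Ds_j=O(\varepsilon)$, so $\mathcal Dz_j=O(\varepsilon^2/\hat s_j)$. On the same set,
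$$\mathcal D^2s_i=2\mathcal Dz_i,\qquad \mathcal D^2s_{i\pm1}=-\mathcal Dz_i-\mathcal Dz_{i\pm2}.$$
Also $\varepsilon/(\hat s_i\hat s_{i\pm2})\le CT_i$ wherever $F$ depends on $s_{i\pm1}$. For $F$ of degree $-m$ supported on this set, the chain rule gives
$$|\mathcal DF|\le C\varepsilon\hat s_i^{-m-1},\qquad\text{and in }\Omega_i,\quad|\mathcal D^2F|\le C\varepsilon\hat s_i^{-m}T_i .\tag{26}$$
In particular $|\mathcal D^2\mathcal L_i|\le CT_i^2$, and these terms contribute at most $C\mathcal N$.

It remains to treat $\|W\|^2$. Let $A_{jk}=\partial_jZ_k$, so that $AW=\sum_i(W_{i+1}-W_i)\nabla z_i$. Differentiating the equation for $\psi_\lambda$ gives
$$\begin{gathered}(\mathcal D+\tfrac12\operatorname{div}Z)W=-AW-\Gamma\psi,\qquad \Gamma=\sum_i\Gamma_i,\\ \Gamma_i=2\beta_i\eta_i\nabla z_i+\tfrac12\nabla d_iz_i+\mathcal D(\beta_i\eta_i)\nabla s_i .\end{gathered}\tag{27}$$
Applying this twice,
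$$\begin{aligned}\tfrac12\frac{d^2}{d\lambda^2}\|W\|^2={}&\|AW+\Gamma\psi\|^2+\operatorname{Re}\,(A^{T}W,\,AW+\Gamma\psi)\\&-\operatorname{Re}\,\big(W,\,(\mathcal DA)W+(\mathcal D\Gamma)\psi\big).\end{aligned}\tag{28}$$

First omit the terms in which a derivative falls on $h$. Then $\Gamma_i=\sum_{|j-i|\le1}\gamma_{ij}\nabla s_j$. Outside $\Omega_i$ only $\gamma_{ii}$ survives. It is the $s_i$-derivative of the left side of (23), so it vanishes too. By (26),
$$|\gamma_{ij}|\le CT_i,\qquad |\mathcal D\gamma_{ij}|\le\frac{C\varepsilon T_i}{\hat s_j},\qquad |\partial_{s_j}z_i|\le\frac{C\varepsilon}{\hat s_j},\qquad |\mathcal D\partial_{s_j}z_i|\le\frac{C\varepsilon^2}{\hat s_i\hat s_j},$$
and $\hat s_j\asymp\hat s_i$ wherever these quantities are nonzero.

Since $W\cdot\nabla s_j=W_{j+1}-W_j$, every term of (28) is at most
$$C\sum_j\Big\|\frac{\varepsilon}{\hat s_j}(W_{j+1}-W_j)\Big\|^2+C\sum_j\langle T_j^2\rangle .$$
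Now
$$W_{j+1}-W_j=(d_j-2\beta_j)\psi+\left[2\beta_j(1-\eta_j)+\beta_{j-1}\eta_{j-1}+\beta_{j+1}\eta_{j+1}\right]\psi ,$$
and $\varepsilon/\hat s_j$ times the square bracket is at most $CT_j$. So the bound is $C\mathcal N$.

The omitted parts of $\nabla z_i$ and $\Gamma_i$, and their $\mathcal D$-derivatives, are $O(1/N)$ multiples of $\nabla\bar x_i$. By (8), $\|W\|^2\le CQ_\lambda$. These parts therefore contribute at most $C\mathcal N+C(Q_\lambda+N)/N$. This proves (25).

**Time evolution:** By (4), $\psi$ evolves with the Hamiltonian $H_0+P_U+\sum_i(r-\mu)(x_i)$, where $U_i=2u(x_i)$. Hence $\partial_t\tilde\rho+2\partial_x(J+u\tilde\rho)=0$, and
$$\frac{d}{dt}\langle P_X\rangle=-\mathcal V_X+\langle P_{\partial_tX+[U,X]}\rangle+\Big\langle\sum_iX_i\,\partial_x(\mu-r)(x_i)\Big\rangle ,\tag{29}$$
where $[U,X]=U\cdot\nabla X-X\cdot\nabla U$.

Take $X=Z$ at $\lambda=0$, for a slow $h(x,t)$. The components of $Z$ are $O(\varepsilon)$. Those of $\partial_tZ$ and $[U,Z]$ are $O(\varepsilon/N)$, because $|U\cdot\nabla s_j|\le Cs_j/N$ and $|\partial_{s_j}z_i|\le C\varepsilon/\hat s_j$. With $Q\le CN$ we get
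$$\langle P_Z\rangle=O(N),\qquad \frac{d}{dt}\langle P_Z\rangle=-\mathcal V_Z+O(1).$$
Integrating (20) in time therefore gives
$$\Big|\int_0^t\mathcal R[h]\,dt'\Big|\le C\int_0^t\mathcal E_+\,dt'+CN .\tag{30}$$

Next take $X_i=\varphi(x_i)$ with $\varphi$ slow. Direct differentiation gives
$$\mathcal V_X=\sum_i\int\Big(-2\varphi'(x_i)|\partial_i\psi|^2+\tfrac12\varphi'''(x_i)|\psi|^2\Big)+\Big\langle\sum_{i<j}[\varphi(x_i)-\varphi(x_j)]\,v_\varepsilon'(x_i-x_j)\Big\rangle .$$
Use $\varepsilon\partial_\varepsilon v_\varepsilon=-2v_\varepsilon-sv_\varepsilon'$, Taylor's formula and (8). The result is $\mathcal V_X=-\Sigma[\partial_x\varphi]+O(N^{-2})$.

The continuity equation for $n$ implies
$$(\partial_t+2u\partial_x)\mu=-2p_n\partial_xu,\qquad \frac{d}{dt}\int p=2\int(p-np_n)\,\partial_xu .$$
When (5) is differentiated, the terms $\int J\,\partial_x\mu$ cancel, and we obtain
$$\frac{d\mathcal E}{dt}=\mathcal V_U+2\int(p+p_n\tilde\rho)\,\partial_xu-2\int J\,\partial_xr=-2\mathcal R[\partial_xu]+O(\delta).\tag{31}$$
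Apply (30) with $h=N\partial_xu$. Gronwall's inequality gives $\mathcal E_+(t)\le CN\delta$, which is the first half of (6).

A coercivity argument would now bound $\Delta$ only by $\sqrt\delta$, too weak to see the scattering length. We use duality instead. Let $\varphi_1,\varphi_2$ solve
$$\begin{aligned}&\partial_t\varphi_1+2u\,\partial_x\varphi_1+\mu_n\partial_x(n\varphi_2)=0,\\&\partial_t\varphi_2+2u\,\partial_x\varphi_2-2\varphi_2\,\partial_xu+2\partial_x\varphi_1=0,\end{aligned}$$
backward from the data $(\varphi,0)$ or $(0,\varphi)$ at time $t$. For small $\varepsilon$ this linear system is strictly hyperbolic, with speeds $2u\pm\sqrt{2n\mu_n}$. Integration along characteristics bounds its solution in $C^4$ in the slow variables.

Equation (29), the equation for $\tilde\rho$, and $\partial_xp=n\,\partial_x\mu$ give
$$\frac{d}{dt}\int(\varphi_1\tilde\rho+\varphi_2J)\,dx=\mathcal R[\partial_x\varphi_2]+O(\delta).\tag{32}$$
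By (30) with $h=N\partial_x\varphi_2$, the time integral of the right side is $O(N\delta)$. Hence $\Delta(t)\le C\Delta(0)+C\delta$, which completes (6).

**Density profiles in external potentials:** It remains to treat the ground state of $H_0-\sum_i\mu(n(x_i))$. It minimizes $\mathcal E$, so a trial state suffices to prove $\mathcal E\le CN\delta$. As in Ref. [10], we use boxes and insert the scattering solution for one close pair. To reach the accuracy $\varepsilon^2$ we also shift the coordinates as for hard rods [3].

Take $\nu\le\varepsilon^{-2}$ particles in $[0,L]$ with $L\asymp\nu$. Put
$$y_i=x_i-(i-1)a,\qquad \zeta_i=y_{i+1}-y_i=s_i-a,\qquad L'=L-(\nu-1)a .$$
Let $\Psi_F(y)$ be the Slater determinant of the lowest $\nu$ sine modes on $[0,L']$, normalized on the ordered region and continued analytically. Its energy is
$$E_F=\frac{\pi^2}{L'^2}\sum_{m=1}^\nu m^2=Le(\nu/L)+O(L\varepsilon^2+1).$$

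Let $\Theta$ be a function of the second smallest gap. It vanishes below $2\varepsilon$, equals $1$ above $3\varepsilon$, and is linear in between. Our trial state is $\Theta\psi_1$, with
$$\psi_1=\Psi_F(y)\prod_i\frac{f_\varepsilon(s_i)}{\zeta_i}.$$
It vanishes at the walls of the box.

On the support of $\Theta$, non-adjacent pairs do not interact and at most one factor of the product differs from $1$. If it is the $i$th, then $\psi_1=f_\varepsilon(s_i)G_i$. Here $G_i=\Psi_F/\zeta_i$ is smooth, and it is even in $\zeta_i$ at fixed $y_i+y_{i+1}$. The equations for $f_\varepsilon$ and $\Psi_F$ give
$$(H_0-E_F)\psi_1=4\left(f_\varepsilon/\zeta_i-f_\varepsilon'\right)\partial_{\zeta_i}G_i ,$$
which vanishes for $s_i\ge\varepsilon$. Integration by parts gives
$$Q(\Theta\psi_1)-E_F\|\Theta\psi_1\|^2=\int|\nabla\Theta|^2\psi_1^2+\int\Theta^2\psi_1(H_0-E_F)\psi_1+\oint\Theta^2\psi_1\partial_{\mathbf n}\psi_1 .\tag{33}$$

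Fix up to four arguments of $\Psi_F$, differentiate up to three times in them, and integrate the square over the other arguments in increasing order. The result is a Gram determinant. It is at most $C$ by Hadamard's inequality, because the occupied momenta are bounded.

By Taylor's formula the same bound holds for $G_i$, for $\zeta_i^{-1}\partial_{\zeta_i}G_i$, and for $G_i/\zeta_j$ with $j\ne i$. The sums over $i$ and $j$ cost nothing, since the fixed coordinates determine their own places in the ordering.

The last two terms of (33) are therefore $O(L\varepsilon^3)$. In the first term two gaps are at most $3\varepsilon$, and $\psi_1^2\le C\varepsilon^4(G_i/\zeta_j)^2$. The fixed coordinates range over a volume $O(L^2\varepsilon^2)$. So this term is $O(L^2\varepsilon^4)=O(L\varepsilon^2)$.

Likewise $\|\Theta\psi_1\|^2\ge1-CL\varepsilon^3\ge\frac12$. The energy of the box is thus at most $Le(\nu/L)+C(L\varepsilon^2+1)$.

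Divide the ring into intervals on which $\int n\,dx$ is an integer $\nu\asymp\min(\varepsilon^{-2},N^{1/2})$, with $\nu\le\varepsilon^{-2}$. Shorten each interval by $\varepsilon$, so that different intervals do not interact. The symmetrized product of the box states has
$$\mathcal E\le CN(\varepsilon^2+1/\nu+\nu/N)\le CN\delta .$$

The ground state is real, so $J=0$. It is stationary, so (29) with $u=r=0$ gives $\mathcal V_Z=O(1)$. By (20), $|\mathcal R[h]|\le CN\delta$. Equation (29) with $X_i=\varphi(x_i)$ gives
$$\int\tilde\rho\,\mu_n\partial_x(n\varphi)\,dx=-\mathcal R[\partial_x\varphi]+O(N^{-2}).$$
Given a test function $\varphi_0$, solve $N\mu_n\partial_x(n\varphi)=\varphi_0-c_0$, with the constant $c_0$ chosen to make $\varphi$ periodic. Since $\int\tilde\rho\,dx=0$, we obtain $\Delta\le C\delta$. Thus (6) applies, with a larger $C_0$, and the theorem is proved.

This result also shows where the quintic theory stops. Let $V$ be a fixed smooth function of $x/N$, and suppose that the quintic Thomas–Fermi profile $n_{TF}=\sqrt{\mu_{TF}-V}/\pi$ is strictly positive. Solve $\mu(n)+V=\text{const}$ at fixed particle number. In the sense of (5), the exact ground-state density is
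$$\rho=n_{TF}+\frac{4a}{3}\left(\frac{\overline{n_{TF}^{\,2}}}{\overline{n_{TF}^{-1}}}\,\frac1{n_{TF}}-n_{TF}^2\right)+O(\varepsilon^2+N^{-1/3}),\tag{34}$$
where bars denote averages over the ring. The term in parentheses vanishes identically only for constant $V$. For $a\ne0$ and any other such $V$, the error of the quintic theory at large $N$ is therefore exactly of first order in $\varepsilon$.

In conclusion, the large-scale motion of a dilute one-dimensional Bose gas follows Eq. (1) up to second order in the gas parameter, uniformly in the size of the system. To this accuracy the interaction enters only through its scattering length. The proof requires a smooth potential and a smooth flow without vacuum. It does not test the gradient term of Eq. (1), which is smaller than our error, and so it makes no claim about solitons or about the motion after a shock.

---

[1] T. Kinoshita, T. Wenger and D. S. Weiss, Science **305**, 1125 (2004); B. Paredes *et al.*, Nature **429**, 277 (2004).

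[2] N. Malvania *et al.*, Science **373**, 1129 (2021).

[3] M. Girardeau, J. Math. Phys. **1**, 516 (1960).

[4] E. B. Kolomeisky, T. J. Newman, J. P. Straley and X. Qi, Phys. Rev. Lett. **85**, 1146 (2000).

[5] E. H. Lieb and W. Liniger, Phys. Rev. **130**, 1605 (1963); V. Dunjko, V. Lorent and M. Olshanii, Phys. Rev. Lett. **86**, 5413 (2001); P. Öhberg and L. Santos, Phys. Rev. Lett. **89**, 240402 (2002).

[6] G. E. Astrakharchik, arXiv:cond-mat/0507711; Z. D. Zhang *et al.*, arXiv:1312.7005.

[7] B. Doyon, J. Dubail, R. Konik and T. Yoshimura, Phys. Rev. Lett. **119**, 195301 (2017).

[8] M. D. Girardeau and E. M. Wright, Phys. Rev. Lett. **84**, 5239 (2000); B. Damski, arXiv:cond-mat/0306394.

[9] E. H. Lieb, R. Seiringer and J. Yngvason, Commun. Math. Phys. **244**, 347 (2004).

[10] J. Agerskov, R. Reuvers and J. P. Solovej, arXiv:2203.17183.

[11] B. Nachtergaele and H.-T. Yau, arXiv:math-ph/0209027.

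[12] X. Chen, S. Shen, J. Wu and Z. Zhang, arXiv:2112.14897; J. Chong, S. Shen and Z. Zhang, arXiv:2409.14812.

[13] C. M. Dafermos, Arch. Ration. Mech. Anal. **70**, 167 (1979); Y. Brenier, Commun. Partial Differ. Equ. **25**, 737 (2000).

[14] M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, A. Laptev and J. Tidblom, arXiv:math/0608299; B. Sutherland, J. Math. Phys. **12**, 246 (1971); A. del Campo, arXiv:2005.03904.

[15] M. Rosenzweig, arXiv:2110.04195.

[16] G. Glaeser, Ann. Inst. Fourier **13**, 203 (1963).
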